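\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\FillVol}{FillVol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\dv}{div}

\title[Heat kernels and filling volume]{Heat kernels and dimension-free
filling volume inequalities under a lower Ricci bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The published proofs of Gromov's inequality
$\FillVol(M)\le c_n\Vol(M)^{(n+1)/n}$ give constants which grow faster
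than exponentially with the dimension~$n$. We prove it with the constant
$1+O(n^{-1/3})$ for all closed manifolds of nonnegative Ricci curvature,
orientable or not, and more generally whenever
$\Ric\ge -n^{-50}\Vol(M)^{-2/n}$. No bound on the diameter or on the
injectivity radius is needed. The filling is made of averages of heat
kernels taken at different times, and its volume is estimated through
their entropy. Whether a dimension-free constant exists without any
curvature assumption remains open.
\end{abstract}

\maketitle
\tableofcontents

This paper is concerned with the growth, as the dimension increases, of
the constant in Gromov's filling volume inequality. We show that there is
no growth at all among manifolds whose Ricci curvature is nonnegative, or
almost nonnegative at the scale of their volume.

\section{History of the constant}

In \cite{Gr}, M.~Gromov proved that every closed Riemannian
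$n$-manifold satisfies
\begin{equation}\label{gromov}
\FillVol(M)\le c_n\Vol(M)^{(n+1)/n}.
\end{equation}
We let $c_n$ denote the best constant. A much shorter proof was found by
S.~Wenger \cite{We}, who also lowered the constant: he obtains $27^n n!$
for cycles in $L^\infty$, measured with Gromov's mass$^*$. Passing from
chains in $L^\infty$ to Riemannian fillings costs at most a factor
$(n+1)^{(n+1)/2}$, by John's theorem (see \cite{Iv,Zu}). In particular
\begin{equation}\label{crude}
c_n\le n^{2n}\qquad\text{for all large $n$.}
\end{equation}

The basic example suggests something very different. The round sphere is
filled by a hemisphere, which is conjecturally its best filling
\cite{Gr}, and
\begin{equation}\label{hemi}
\lim_{n\to\infty}\frac{\frac12\Vol(S^{n+1})}{\Vol(S^n)^{(n+1)/n}}
=\frac1{2\sqrt e}.
\end{equation}
This leads to the problem of deciding whether \eqref{gromov} holds with a
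constant independent of~$n$.

More is known for neighbouring inequalities. For the filling radius and
the systole, A.~Nabutovsky \cite{Na}, developing a method of P.~Papasoglu
\cite{Pa}, obtained constants linear in~$n$; these results do not bound
the volume of the filling. For cycles in Euclidean space the optimal
constant is due to F.~Almgren \cite{Al}, and we refer to A.~Lytchak
\cite{Ly} for recent work on CAT(0) spaces. A closed manifold, however,
has no distance preserving embedding in such a space. Finally,
M.~Brunnbauer \cite{Br} showed that for $n\ge3$ the best constant for the
metrics on a given manifold depends only on its dimension and
orientability. Thus the problem can be made easier by geometric
hypotheses, but hardly by topological ones. We do not know of a published
bound which is even exponential in~$n$, already for flat tori.

\section{Two flat tori}\label{stori}

This section is informal, and the proofs do not depend on it.

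To fill $M$ one has to deform all $1$-Lipschitz functions on $M$ to
constants. The heat flow does this. It contracts $M$ through a family of
metrics $h_t$, and it moves with speed at most $\sqrt{n/2t}$. Two tori of
volume one show what can happen.

Consider first a rectangular torus with $n-1$ very long sides and one
very short side. Its diameter is arbitrarily large, so a cone is a poor
filling. The heat flow, on the other hand, collapses the short circle
almost at once. The determinant of $h_t$ is then tiny, although its trace
has only dropped from $n$ to about $n-1$.

Consider next the cubic torus. Here very little volume is lost until $t$
is of order $1/\log n$, so the heat flow sweeps out a volume of order
$\sqrt{n/\log n}$. At times of order one, however, the trace of $h_t$ has
dropped by a multiple of~$n$. We may then keep a fraction $1-r^2$ of each
function at rest, and apply the heat flow only to the remaining
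fraction~$r^2$. The length travelled is of order $r\sqrt n$ and the
volume is multiplied by $e^{-cnr^2}$, so the total cost is bounded.

We shall prove that at most points of $M$ one of these two mechanisms is
available, and that a single filling benefits from both.

\section{Statement of the main results}

All manifolds are smooth and connected.

\begin{definition}
A \emph{filling} of a closed Riemannian $n$-manifold $(M,g)$ is a compact
$(n+1)$-dimensional pseudomanifold $W$ with $\partial W=M$, oriented if
$M$ is, carrying a piecewise smooth Riemannian metric for which the
inclusion $M\to W$ preserves distances. The infimum of the volumes of the
fillings is denoted by $\FillVol(M,g)$.
\end{definition}

\begin{theorem}\label{tmain}
There is an absolute constant $C$ with the following property. If $M$ is
a closed Riemannian $n$-manifold with
\begin{equation}\label{hyp}
\Ric\ge -n^{-50}\,\Vol(M)^{-2/n},
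\end{equation}
in particular if $\Ric\ge0$, then
\[
\FillVol(M)\le\bigl(1+Cn^{-1/3}\bigr)\Vol(M)^{(n+1)/n}.
\]
\end{theorem}

Condition \eqref{hyp} is scale invariant. It holds when $\Ric\ge-1$ and
$\Vol(M)\le n^{-25n}$. Hence the theorem eventually applies along any
sequence of metrics whose volume tends to zero with Ricci curvature
bounded below.

The proof uses the metrics $w_t$ of N.~Gigli and C.~Mantegazza \cite{GM}.
These are induced on $M$ by sending each point to its heat kernel at
time~$t$, regarded as a point of the Wasserstein space; see
Section~\ref{sprel}. One step is the following estimate of their volume.

\begin{theorem}\label{tdecay}
Let $M$ be a closed Riemannian manifold of dimension $n\ge10$ with
$\Ric\ge-K$, where $K\ge0$. If $t>0$ and $Kt\le n^{-2}$, then
\[
\Vol(M,w_t)\le3\left(\frac{\Vol(M)^{2/n}}{11\,t}\right)^{n/24}\Vol(M).
\]
\end{theorem}

\begin{remark}
Theorem~\ref{tmain} solves the problem of Section~1 only under the
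assumption \eqref{hyp}. We obtain no new bound for $c_n$ itself, because
we need a Poincar\'e inequality for the heat kernel with essentially its
Euclidean constant. Nor do we prove a matching lower bound. If the
hemisphere is a minimal filling, then by \eqref{hemi} our constant is
asymptotically within a factor $2\sqrt e$ of the best one. We have not
tried to optimize the exponent $50$.
\end{remark}

Section~\ref{scontr} collects the contraction properties of the heat
flow. In Section~\ref{sent} we show that a manifold of small volume must
lose trace, and in Section~\ref{sdet} that losses of trace at different
scales add up in the determinant. Sections~\ref{sfill} and~\ref{sproof}
contain the construction of the filling. The standard facts (A1)--(A5)
used along the way are stated in the appendix.

\section{The transport metric}\label{sprel}

From now on we assume that
\begin{equation}\label{standing}
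n\ge10,\qquad\Vol(M,g)=1,\qquad\Ric\ge-K,\qquad 0\le Kt_*\le n^{-2},
\end{equation}
and the times under consideration lie in $(0,t_*]$. Notice that
$e^{2Kt}\le17/16$. Gradients, traces and determinants refer to $g$ unless
another metric is indicated. We write $k(\xi)$ for $k(\xi,\xi)$.

Let $P_t=e^{t\Delta}$, let $p=p(x,y,t)$ be the heat kernel, and let
$\mu_{x,t}=p(x,y,t)\,dy$. If $\xi$ is tangent to $M\times(0,t_*]$ at
$(x,t)$, we denote by $\rho_\xi(y)$ the derivative of $p$ along~$\xi$.
Since $\int\rho_\xi=0$, the equation
\[
-\dv_y(p\nabla\varphi_\xi)=\rho_\xi
\]
has a unique solution with $\int\varphi_\xi\,dy=0$. It is linear in $\xi$
and smooth in all variables.

\begin{definition}
We define two symmetric tensors on $M\times(0,t_*]$ by
\[
w(\xi,\xi')=\int\langle\nabla\varphi_\xi,\nabla\varphi_{\xi'}\rangle
\,d\mu_{x,t},\qquad h=e^{-2Kt}w.
\]
Their restrictions to $M\times\{t\}$ are denoted by $w_t$ and $h_t$, and
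we set
\[
\delta_t=n-\tr h_t,\qquad \ell_t=-\tfrac12\log\det h_t.
\]
\end{definition}

The tensor $w_t$ is positive definite. Indeed, if $v\in T_xM$ and
$\rho_v=0$, then the derivative along $v$ of every eigenfunction of
$\Delta$ vanishes, so $v=0$.

If $f$ is smooth and $u(x,t)=P_tf(x)$, then
\begin{equation}\label{du}
du(\xi)=\int f\rho_\xi\,dy
=\int\langle\nabla f,\nabla\varphi_\xi\rangle\,d\mu_{x,t}.
\end{equation}
Therefore
\begin{equation}\label{dual}
du(\xi)^2\le w(\xi)\,P_t|\nabla f|^2(x),
\end{equation}
and the choice $f=\varphi_\xi$ shows that $w(\xi)$ is the best constant
in this inequality.

Finally we introduce the entropy and the pointed Nash entropy,
\[
H(x,t)=-\int p\log p\,dy,\qquad N(x,t)=H(x,t)-\frac n2\log(4\pi et).
\]
Jensen's inequality gives $H\le\log\Vol(M)=0$. Since
$\varphi_{\partial_t}$ equals $-\log p$ up to a constant, we also have
\begin{equation}\label{cross}
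w(\xi,\partial_t)=-\int\rho_\xi\log p\,dy=dH(\xi).
\end{equation}

\section{Contraction estimates}\label{scontr}

The first lemma is known. Part (a) is the computation of F.~Otto and
M.~Westdickenberg \cite{OW}, see also \cite{GM}. Part (b) is an
infinitesimal form of the two-time Wasserstein estimates of
\cite{BGL2,Ku}. We include the short proof.

\begin{lemma}\label{lcontr}
\textup{(a)} We have $h_t\le g$, and for $v\in T_xM$
\[
\partial_th_t(v)\le-2e^{-2Kt}\int|\nabla^2\varphi_v|^2\,d\mu_{x,t}.
\]
In particular $\delta_t$ and $\ell_t$ are nonnegative and nondecreasing
in~$t$.

\textup{(b)} We have $h\le g+\frac n{2t}\,dt^2$.
\end{lemma}

\begin{proof}
The inequality $h_t\le g$ follows from (A1) and the optimality of
\eqref{dual}. Fix $v\in T_xM$ and a smooth function $b(s)$. Let $\rho$,
$\varphi$ correspond to the vector $\xi=v+b(s)\partial_t$ at $(x,s)$, and
put
\[
q(s)=w(\xi)=2\int\varphi\rho\,dy-\int|\nabla\varphi|^2p\,dy.
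\]
The last expression is stationary in $\varphi$, and
$\partial_s\rho=\Delta_y\rho+b'\Delta_yp$. Integrating by parts and using
Bochner's formula, we find
\begin{align*}
q'&=\int\bigl(2\langle\nabla\Delta\varphi,\nabla\varphi\rangle
-\Delta|\nabla\varphi|^2+2b'\Delta\varphi\bigr)\,d\mu_{x,s}\\
&\le2Kq+\int\bigl(-2|\nabla^2\varphi|^2+2b'\Delta\varphi\bigr)
\,d\mu_{x,s}.
\end{align*}
For $b=0$ this gives (a).

For (b) take $b(s)=as/t$ with $a\in\R$. Since
$(\Delta\varphi)^2\le n|\nabla^2\varphi|^2$, the last integrand is at
most $n(b')^2/2$. Hence $(e^{-2Ks}q)'\le na^2/(2t^2)$. By (A3),
\[
q(s)^{1/2}\le w_s(v)^{1/2}+|b(s)|\,w(\partial_t)^{1/2}
\le e^{Ks}|v|+O(\sqrt s)\qquad\text{as }s\to0.
\]
Integration over $(0,t)$ gives
$h(v+a\partial_t)\le|v|^2+na^2/(2t)$.
\end{proof}

\begin{lemma}\label{lsemi}
Let $s+\tau\le t_*$, and let $\varphi_v$ be associated with $v\in T_xM$
at time~$s$. Then
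\begin{equation}\label{semi1}
w_{s+\tau}(v)\le\int w_\tau(\nabla\varphi_v)\,d\mu_{x,s}.
\end{equation}
Moreover
\begin{equation}\label{semi2}
P_s\delta_\tau\le\delta_{s+\tau}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{du}, \eqref{dual} and the Cauchy--Schwarz inequality,
\[
dP_{s+\tau}f(v)^2
=\Bigl(\int dP_\tau f(\nabla\varphi_v)\,d\mu_{x,s}\Bigr)^2
\le P_{s+\tau}|\nabla f|^2(x)\int w_\tau(\nabla\varphi_v)\,d\mu_{x,s}.
\]
This proves \eqref{semi1}. Starting instead from the formula
$dP_{s+\tau}f(v)=\E\,dP_\tau f(Q_sv)$ of (A1), the same argument gives
$w_{s+\tau}(v)\le\E\,w_\tau(Q_sv)$, that is,
\[
h_{s+\tau}(v)\le\E\,h_\tau(e^{-Ks}Q_sv).
\]
The map $e^{-Ks}Q_s$ has norm at most one. Summing over an orthonormal
basis of $T_xM$ we get $\tr h_{s+\tau}\le P_s(\tr h_\tau)$, which is
\eqref{semi2}.
\end{proof}

\section{Entropy and trace}\label{sent}

The entropy of the Euclidean heat kernel tends to infinity, whereas
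$H\le0$. We show that this discrepancy forces a loss of trace. The next
lemma is close to the estimates for the pointed Nash entropy due to L.~Ni
\cite{Ni} and, for Ricci flows, to R.~Bamler \cite{Ba}.

\begin{lemma}\label{lnash}
The following inequalities hold, with derivatives taken in $(x,t)$:
\[
(\partial_t-\Delta)N\ge-\frac{\delta_t}{2t},\qquad
\frac12|\nabla N|^2\le-\partial_tN+2nK.
\]
\end{lemma}

\begin{proof}
Let $m$ be the mean of $\varphi_v$ with respect to $\mu_{x,t}$. The
Poincar\'e inequality (A2) gives
\[
w_t(v)^2=\Bigl(\int(\varphi_v-m)\rho_v\,dy\Bigr)^2
\le2te^{2Kt}\,w_t(v)\int\frac{\rho_v^2}p\,dy.
\]
Thus $h_t(v)\le2t\int\rho_v^2/p$. Since $p$ solves the heat equation also
in the variable~$x$,
\[
(\partial_t-\Delta)H=\int\frac{|\nabla_xp|^2}p\,dy
\ge\frac{\tr h_t}{2t}=\frac{n-\delta_t}{2t}.
\]
This is the first inequality.

By Lemma~\ref{lcontr}(b) the tensor $g+\frac n{2t}dt^2-h$ is nonnegative.
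We apply the Cauchy--Schwarz inequality for this tensor to a unit vector
$v$ and to $\partial_t$. By \eqref{cross} the result is
\[
e^{-4Kt}\,dH(v)^2\le\frac n{2t}-e^{-2Kt}\partial_tH.
\]
Hence $e^{-2Kt}|\nabla N|^2\le-\partial_tN+n(e^{2Kt}-1)/(2t)$, and the
second inequality follows from \eqref{standing}.
\end{proof}

For $\lambda\in(1,2]$ we define the accumulated loss of trace near $x$ by
\[
S_\lambda(x,t)=\int_0^tP_{\lambda\tau}\delta_\tau(x)\,
\frac{d\tau}{2\tau}.
\]
We need to know that it is large outside a very small set, and not only
on average. The device is to use a Brownian motion somewhat faster than
the heat flow, so that the second inequality of Lemma~\ref{lnash} absorbs
the fluctuations of~$N$.

\begin{proposition}\label{pFK}
Let $0<\eta\le1/2$ and $\lambda=1+2\eta$. Then
\[
\int_Me^{-\eta S_\lambda(x,t)}\,dx\le2\,(4\pi et)^{-\eta n/(2\lambda)}.
\]
\end{proposition}

\begin{proof}
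By Lemma~\ref{lnash},
\[
(\partial_t-\lambda\Delta)N
=\lambda(\partial_t-\Delta)N-2\eta\,\partial_tN
\ge-\frac{\lambda\delta_t}{2t}+\eta|\nabla N|^2-4\eta nK.
\]
Put $U=\exp\bigl(\frac\eta\lambda(N+4\eta nKt)\bigr)$. Then
\[
(\partial_t-\lambda\Delta)U
=\frac\eta\lambda\,U\bigl((\partial_t-\lambda\Delta)N+4\eta nK
-\eta|\nabla N|^2\bigr)\ge-\frac{\eta\delta_t}{2t}\,U.
\]

Let $X$ be the diffusion with generator $\lambda\Delta$ whose initial law
is the volume measure. By reversibility, $Y_\tau=X_{t-\tau}$,
$0\le\tau\le t$, is a diffusion with the same law. We apply (A4) on
$[\eps,t]$ and integrate over~$M$. Using then Jensen's inequality
conditionally on $Y_0$, we obtain
\begin{align*}
\int_MU(x,t)\,dx
&\ge\min U(\cdot,\eps)\;
\E\exp\Bigl(-\eta\int_\eps^t\delta_\tau(Y_\tau)\frac{d\tau}{2\tau}\Bigr)\\
&\ge\min U(\cdot,\eps)\int_Me^{-\eta S_\lambda(x,t)}\,dx.
\end{align*}
By (A3), $\min U(\cdot,\eps)\to1$ as $\eps\to0$. On the other hand
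$H\le0$ and $4\eta^2nKt\le1/n$, so that
$U(x,t)\le2(4\pi et)^{-\eta n/(2\lambda)}$.
\end{proof}

\section{Trace and determinant}\label{sdet}

We now show that a loss of trace keeps reducing the determinant for as
long as it persists, even if it always concerns the same direction. The
difficulty is that the $n$ vector fields $\nabla\varphi_v$ might all
avoid that direction. But fields with small covariant derivative are
almost orthonormal at most points, and so they cannot avoid it. This use
of the Poincar\'e inequality is familiar from T.~Colding's work on volume
convergence \cite{Co}. Here we need a form of it which is linear and
independent of the dimension.

\begin{proposition}\label{pdet}
If $s+\tau\le t_*$, then at every point of $M$
\[
P_s\delta_\tau\le4(\ell_{s+\tau}-\ell_s)+17\,s\,\partial_s\ell_s.
\]
\end{proposition}

\begin{proof}
Fix $x$ and write $\mu=\mu_{x,s}$. Choose a $w_s$-orthonormal basis
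$v_1,\dots,v_n$ of $T_xM$, with associated functions
$\varphi_1,\dots,\varphi_n$ at time~$s$. Define $V(y):\R^n\to T_yM$ by
$Ve_i=\nabla\varphi_i$, and let $A=(V^*V)^{1/2}$. We denote the
Hilbert--Schmidt norm by $\|\cdot\|$. By the choice of the basis and by
Lemma~\ref{lcontr}(a),
\begin{equation}\label{gram}
\int A^2\,d\mu=\Id,\qquad
\sum_i\int|\nabla^2\varphi_i|^2\,d\mu\le\partial_s\ell_s(x).
\end{equation}

We first show that $A$ is close to the identity. Applying (A5) in
parallel frames along geodesics, we see that $A$ is Lipschitz and that
$\|\nabla A\|^2\le2\sum_i|\nabla^2\varphi_i|^2$ almost everywhere. Let
$\bar A=\int A\,d\mu$. Since
$\Id-\bar A^2=\int(A-\bar A)^2\,d\mu\ge0$, we have $0\le\bar A\le\Id$ and
therefore $\bar A\ge\bar A^2$. Using (A2) for each entry of $A$, and then
\eqref{gram}, we get
\begin{equation}\label{near}
\begin{split}
\int\|\Id-A\|^2\,d\mu&=2\tr(\Id-\bar A)\le2\tr(\Id-\bar A^2)\\
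&=2\int\|A-\bar A\|^2\,d\mu
\le8se^{2Ks}\,\partial_s\ell_s\le\frac{17}2\,s\,\partial_s\ell_s.
\end{split}
\end{equation}

Next, let $B(y)$ be the symmetric endomorphism of $T_yM$ representing
$g-h_\tau$. Then $0\le B\le\Id$ and $\tr B=\delta_\tau$. At each point we
can write $V=OA$, where $O:\R^n\to T_yM$ is an isometry. It follows that
\begin{equation}\label{polar}
\delta_\tau=\|B^{1/2}O\|^2\le2\|B^{1/2}V\|^2+2\|\Id-A\|^2.
\end{equation}
By \eqref{gram} and \eqref{semi1},
\[
\int\|B^{1/2}V\|^2\,d\mu
=n-\sum_i\int h_\tau(\nabla\varphi_i)\,d\mu
\le n-e^{-2K\tau}\sum_iw_{s+\tau}(v_i).
\]
The right hand side equals $\sum_i(1-\theta_i)$, where the $\theta_i$ are
the eigenvalues of $h_{s+\tau}$ relative to $h_s$ at~$x$. It is thus at
most $-\sum_i\log\theta_i=2(\ell_{s+\tau}-\ell_s)$. We conclude by
integrating \eqref{polar} and using \eqref{near}.
\end{proof}

\begin{lemma}\label{lS}
If $\lambda\in(1,2]$ and $3t\le t_*$, then
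$S_\lambda(x,t)\le10\,\ell_{3t}(x)$.
\end{lemma}

\begin{proof}
Take $s=\lambda\tau$ in Proposition~\ref{pdet} and integrate with respect
to $d\tau/\tau$ over $(\eps,t)$. Recall that $\ell$ is nonnegative and
nondecreasing. The first term contributes
\[
4\int_{\lambda t}^{(\lambda+1)t}\ell_s\,\frac{ds}s
-4\int_{\lambda\eps}^{(\lambda+1)\eps}\ell_s\,\frac{ds}s
\le(4\log2)\,\ell_{3t}.
\]
The second contributes
$17(\ell_{\lambda t}-\ell_{\lambda\eps})\le17\,\ell_{3t}$. Since
$4\log2+17<20$, the lemma follows as $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tdecay}]
The statement is scale invariant, so we may assume \eqref{standing}. Take
$\eta=1/10$ and $\lambda=6/5$. Lemma~\ref{lS}, Proposition~\ref{pFK} and
the inequality $4\pi e/3>11$ give, for all $t\le t_*$,
\begin{equation}\label{decay}
\Vol(M,h_t)=\int_Me^{-\ell_t}\,dx
\le\int_Me^{-S_\lambda(x,t/3)/10}\,dx\le2\,(11\,t)^{-n/24}.
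\end{equation}
Finally $\Vol(M,w_t)=e^{nKt}\Vol(M,h_t)$, and $2e^{1/n}\le3$.
\end{proof}

\section{Fillings by averages of heat kernels}\label{sfill}

The volume of a nonnegative symmetric tensor is defined as for a
Riemannian metric. We call a smooth function $f$ on $M$ \emph{short} if
$|\nabla f|\le1$.

\begin{lemma}\label{lfill}
Let $M\times[0,1]$ be divided into finitely many slabs $M\times[a,b]$,
and let $k$ be a nonnegative symmetric tensor which is continuous on each
closed slab. Let $g_1$ be a Riemannian metric on~$M$. Suppose that for
every short $f$ there is a continuous function $u$ on $M\times[0,1]$, of
class $C^1$ on each slab, such that
\[
u(\cdot,0)=f,\qquad du\otimes du\le k,\qquad
u(\cdot,1)\text{ is $1$-Lipschitz for }g_1.
\]
Then $\FillVol(M,g)\le\Vol(k)+\FillVol(M,g_1)$.
\end{lemma}

\begin{proof}
There is a smooth Riemannian metric $k'\ge k$ whose volume is as close as
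we wish to $\Vol(k)$. To get it, approximate $k$ from above inside each
slab, and use a fixed large metric in thin layers around the interfaces.

Put $g_0=g$. To each end $M\times\{i\}$ attach a collar with the metric
\[
\eps^2dr^2+(1-r)\,k'|_{M\times\{i\}}+r\,g_i,\qquad0\le r\le1.
\]
To the free end of the collar with $i=1$ attach a filling $W_1$ of
$(M,g_1)$. The resulting pseudomanifold $W$ induces the metric $g$ on its
boundary.

We extend $u$ to the collars independently of $r$, and to $W_1$ by
McShane's theorem. The extension is $1$-Lipschitz on~$W$. Since short
functions determine the distance of $(M,g)$, it follows that $W$ is a
filling. The volume of the collars tends to zero with~$\eps$.
\end{proof}

\begin{definition}
A \emph{schedule} is a smooth function
$t=t(\omega,r):[0,1]\times I\to(0,t_*]$, where $I$ is an interval. We
associate with it the metrics and the speed
\[
\bar h_r=\int_0^1h_{t(\omega,r)}\,d\omega,\qquad
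\sigma(r)=\Bigl(\int_0^1\frac n{2t}\,(\partial_rt)^2\,d\omega\Bigr)^{1/2}.
\]
Its \emph{cost} is $\int_I\Vol(M,\bar h_r)\,\sigma(r)\,dr$.
\end{definition}

\begin{lemma}\label{lsched}
For every schedule there is a smooth nonnegative tensor $k$ on
$M\times I$, of volume at most $e^{2/n}$ times the cost, such that for
every short $f$ the function
\[
u(x,r)=\int_0^1P_{t(\omega,r)}f(x)\,d\omega
\]
satisfies $du\otimes du\le k$.
\end{lemma}

\begin{proof}
Let $k$ be the average over $\omega$ of the pull-backs of $w$ by the maps
$(x,r)\mapsto(x,t(\omega,r))$. The inequality $du\otimes du\le k$ follows
from \eqref{dual} and the Cauchy--Schwarz inequality. By
Lemma~\ref{lcontr}(b) and the definition of $h$,
\[
k|_{TM}\le e^{2Kt_*}\bar h_r,\qquad
k(\partial_r)\le e^{2Kt_*}\sigma(r)^2.
\]
The determinant of a nonnegative block matrix is at most the product of
the determinants of its diagonal blocks. Since $(n+1)Kt_*\le2/n$, the
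volume bound follows.
\end{proof}

\section{Filling volume inequality}\label{sproof}

In this section $n$ is larger than a suitable absolute constant, and
\[
K=n^{-50},\qquad t_*=n^{48},\qquad t_0=n^{-2},\qquad T=\frac1{2\pi}.
\]
The main part of the filling comes from the following schedule, which
passes from time $t_0$ to time $t_0+T$. For small $r$ it gives the same
weight, proportional to $r^2$, to each dyadic range of times in between.

\begin{proposition}\label{pmain}
The schedule
\[
t(\omega,r)=t_0+Te^{-\omega/r^2},\qquad0<r<\infty,
\]
has cost at most $1+O(n^{-1/3})$.
\end{proposition}

\begin{proof}
\emph{The speed.} With $z=\omega/r^2$ we have
$\partial_rt=2Tze^{-z}/r$ and $t\ge Te^{-z}$. Hence
\[
\sigma(r)^2\le2nT\int_0^{1/r^2}z^2e^{-z}\,dz.
\]
It follows that
\begin{equation}\label{speed}
\sigma(r)\le2\sqrt{nT}\,\min\{1,r^{-3}\},\qquad
\int_0^\infty\sigma(r)\,dr\le2\sqrt n.
\end{equation}

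\emph{Two bounds for the density.} Let $j_r=(\det\bar h_r)^{1/2}$. Since
$h_t$ is nonincreasing in $t$, the function $j_r$ is nonincreasing in
$r$, and
\begin{equation}\label{j1}
j_r\le e^{-\ell_{t_0}}\le1.
\end{equation}
Define $r_0$ by $Te^{-1/r_0^2}=t_0/2$, so that $r_0^2\ge1/(2\log n)$, and
put
\[
D(x)=\int_{t_0/2}^T\delta_t(x)\,\frac{dt}t.
\]
For $r\le r_0$, the monotonicity of $\delta$ gives
\[
n-\tr\bar h_r\ge\int_0^1\delta_{Te^{-\omega/r^2}}\,d\omega
=r^2\int_{Te^{-1/r^2}}^T\delta_t\,\frac{dt}t\ge r^2D.
\]
As $\log\det\bar h_r\le\tr\bar h_r-n$, we deduce that for all $r>0$
\begin{equation}\label{j2}
j_r\le\exp\bigl(-\tfrac12\min\{r,r_0\}^2D\bigr).
\end{equation}

\emph{The alternative.} The bounds \eqref{j1} and \eqref{j2} correspond
to the two tori of Section~\ref{stori}. We show that at most points one
of them is effective. Let
\[
\eta=n^{-1/3}\le\frac1{50},\qquad\lambda=1+2\eta,\qquad
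t_1=\frac T{\lambda+1}.
\]
Then $4\pi et_1=e/(1+\eta)$, so that
$\lambda^{-1}\log(4\pi et_1)\ge1-3\eta$. Proposition~\ref{pFK} yields
\[
\int_Me^{-\eta S_\lambda(x,t_1)}\,dx\le2e^{-\eta n(1-3\eta)/2}.
\]
By Markov's inequality the set
\[
M_1=\{x:\ 2S_\lambda(x,t_1)\le(1-5\eta)n\}
\]
has volume at most $2e^{-\eta^2n}=2e^{-n^{1/3}}$.

We split the integral defining $S_\lambda(x,t_1)$ at $\tau=t_0/3$. We use
Lemma~\ref{lS} on the first part and \eqref{semi2} on the second, and
obtain
\[
2S_\lambda(x,t_1)\le20\,\ell_{t_0}(x)
+\int_{t_0/3}^{t_1}\delta_{(\lambda+1)\tau}(x)\,\frac{d\tau}\tau
\le20\,\ell_{t_0}(x)+D(x).
\]
Let $M_2=\{\ell_{t_0}\ge\eta n\}$. Outside $M_1\cup M_2$ we therefore
have $D\ge(1-25\eta)n\ge n/2$.

\emph{The cost.} We use \eqref{j1} on $M_1\cup M_2$ and \eqref{j2} on the
complement. This gives
\[
\Vol(M,\bar h_r)\le e^{-(1-25\eta)nr^2/2}
+2e^{-n^{1/3}}+e^{-n^{2/3}}+e^{-n/(8\log n)}.
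\]
By \eqref{speed} the last three terms contribute $O(1/n)$ to the cost.
The first contributes at most
\[
2\sqrt{nT}\int_0^\infty e^{-(1-25\eta)nr^2/2}\,dr
=\sqrt{\frac{2\pi T}{1-25\eta}}=1+O(n^{-1/3}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tmain}]
By \eqref{gromov} it is enough to treat large~$n$. After scaling,
$\Vol(M)=1$ and \eqref{standing} holds with the above values of $K$
and~$t_*$. We use three schedules in succession:
\begin{itemize}
\item[(i)] $t(\omega,r)=r$ for $0<r\le t_0$. Since $h_t\le g$, its cost
is at most
\[
\int_0^{t_0}\sqrt{n/2r}\,dr=\sqrt{2/n}.
\]
\item[(ii)] The schedule of Proposition~\ref{pmain}.
\item[(iii)] $t(\omega,r)=r$ for $t_0+T\le r\le t_*$. By \eqref{decay}
its cost is at most
\[
2\int_T^\infty(11\,r)^{-n/24}\sqrt{n/2r}\,dr,
\]
which is exponentially small in $n$ because $11\,T>1$.
\end{itemize}

To join them, we restrict (i) and (ii) to large compact subintervals of
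their domains. For short $f$, \eqref{dual} and Lemma~\ref{lcontr} give
\[
|\nabla P_tf|\le2,\qquad
|P_tf-P_sf|\le2\sqrt{2n}\,\bigl|\sqrt t-\sqrt s\bigr|
\qquad(0\le s,t\le t_*).
\]
In (ii), for each $\omega>0$ the time $t(\omega,r)$ tends to $t_0$ as
$r\to0$, and to $t_0+T$ as $r\to\infty$. Given $\eps>0$ we can therefore
choose the subintervals, independently of $f$, with the following
property: the first function provided by Lemma~\ref{lsched} starts within
$\eps$ of $f$, and at each junction the two functions to be joined differ
by at most~$\eps$. We close these three gaps by linear interpolation on
slabs $M\times[0,1]$. There $du\otimes du\le8g+2\eps^2dr^2$, and the
volume of this tensor tends to zero with~$\eps$.

The resulting homotopy ends at $P_{t_*}f$, which by \eqref{dual} is
$1$-Lipschitz for $g_1=w_{t_*}$. Lemmas~\ref{lfill} and~\ref{lsched} now
give
\[
\FillVol(M,g)\le e^{2/n}\bigl(1+O(n^{-1/3})\bigr)+\FillVol(M,g_1).
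\]
By Theorem~\ref{tdecay},
\[
\Vol(M,g_1)\le3\cdot11^{-n/24}\,n^{-2n}\le1.
\]
This volume is so small that the general bound \eqref{crude} suffices: it
gives $\FillVol(M,g_1)\le3\cdot11^{-n/24}$. The theorem follows.
\end{proof}

\section{Appendix}

We state here the standard results used in the paper. The manifold $M$ is
closed, with $\Ric\ge-K$ and $K\ge0$.

\medskip\noindent
(A1) \emph{Derivative formula} \cite{Hs}. Let $X$ be the diffusion with
generator $\Delta$ starting at~$x$. The damped parallel transport
$Q_s:T_xM\to T_{X_s}M$ has operator norm at most $e^{Ks}$, and
$dP_sf(v)=\E\,df(Q_sv)$ for smooth~$f$. In particular
$|\nabla P_sf|^2\le e^{2Ks}P_s|\nabla f|^2$.

\medskip\noindent
(A2) \emph{Poincar\'e inequality} \cite[\S4.7]{BGL1}. For Lipschitz $f$,
\[
P_t(f^2)-(P_tf)^2\le2t\,e^{2Kt}\,P_t|\nabla f|^2.
\]
Indeed the left hand side equals $2\int_0^tP_s|\nabla P_{t-s}f|^2\,ds$,
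to which (A1) applies.

\medskip\noindent
(A3) \emph{Short times.} For fixed $M$, as $t\to0$ and uniformly in $x$,
\[
-\int p\log p\,dy-\frac n2\log(4\pi et)\to0,\qquad
\int\frac{|\nabla_yp|^2}p\,dy=O(1/t).
\]
The first assertion follows from the short time expansion of the heat
kernel, see \cite[Ch.~VI]{Ch} and \cite{Ni}. The second follows by
integrating the Li--Yau inequality \cite{LY}.

\medskip\noindent
(A4) \emph{Feynman--Kac comparison.} Let $U$ and $c$ be smooth on
$M\times[\eps,t]$, with $(\partial_\tau-\lambda\Delta)U\ge-cU$. If $X$ is
the diffusion with generator $\lambda\Delta$ starting at $x$, then
It\^o's formula gives
\[
U(x,t)\ge\E\Bigl[U(X_{t-\eps},\eps)
\exp\Bigl(-\int_\eps^tc(X_{t-\tau},\tau)\,d\tau\Bigr)\Bigr].
\]

\medskip\noindent
(A5) \emph{The Araki--Yamagami inequality} \cite{AY}. For square matrices
$V_1,V_2$ of any size, in the Hilbert--Schmidt norm,
\[
\bigl\|(V_1^*V_1)^{1/2}-(V_2^*V_2)^{1/2}\bigr\|\le\sqrt2\,\|V_1-V_2\|.
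\]

\end{document}
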